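# A cubic law for the full counting statistics of magnetization transport in the Heisenberg circuit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling exponents of the full counting statistics of magnetization transfer in the isotropic spin-1/2 Heisenberg brickwork circuit at infinite temperature. After $n$ time steps, the cumulant-generating function at real tilt $s$ is of order $n|s|^3$, up to an arbitrarily small loss in the exponent of $|s|$. This holds from the scale of typical fluctuations to that of large deviations. The $r$-th absolute moment is $n^{r/3+o(1)}$ for every $r>0$, and both tails of the distribution have exponent $3/2$. These results establish, at the level of exponents, the self-similar scaling seen in process-tensor simulations, and they extend the rigorous theory of spin superdiffusion from two-point functions to the whole distribution. The proof uses the Yang–Baxter equation and trace inequalities, with no hydrodynamic assumption or numerical input.

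*Keywords:* full counting statistics, quantum circuits, Heisenberg model, superdiffusion, large deviations.

## I. Introduction

Spin transport in the isotropic Heisenberg chain is neither ballistic nor diffusive at high temperature. Simulations and kinetic theory give the dynamical exponent $z=3/2$ of the Kardar–Parisi–Zhang (KPZ) class [1,2]. The magnetization transferred across an interface, however, does not follow a KPZ distribution [3–5]. Its full counting statistics (FCS) therefore contains information that linear response misses.

Yadalam and Mitchison [6] recently computed this FCS for the XXZ circuit by compressing the process tensors on either side of the interface. At the isotropic point, their generating function collapses onto a function of $\lambda n^{1/3}$, where $\lambda$ is the counting field. This suggests that the $r$-th cumulant scales as $n^{r/3}$. Their calculation reaches sixth order and about one hundred time steps, without a bound on the truncation error. Analytical results on the FCS include a hydrodynamic theory of the easy-axis regime [7], an exact solution at infinite anisotropy [8], and an effective soliton-gas description of the isotropic point with a fitted cutoff [9].

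In this work we prove that the transferred magnetization $q$ satisfies

$$
c\,n|s|^{3+\varepsilon}-1\;\le\;\ln\overline{e^{sq}}\;\le\;C\,n|s|^{3-\varepsilon}+C \tag{1}
$$

for every $\varepsilon>0$, every depth $n$ and every real $|s|\le1$. We also obtain the growth exponent of every absolute moment and matching upper and lower tail exponents.

The closest rigorous work concerns the two-point function of the continuous-time chain. Takasan [10] proved that its second spatial moment grows as $t^{4/3+o(1)}$. Related derivations appear in Refs. [11–13], which we know through his account and two of which also report a prefactor. References [10–12] reduce the current, in mean square, by averaging it over auxiliary maps that commute with the dynamics. Our Proposition 1 is a local, discrete-time version of that idea. A second-moment bound does not determine higher moments or large deviations, and we add three ingredients:

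- a way to upgrade mean-square bounds on the averaged current to exponential bounds;
- control, at all orders, of the noncommutativity of the two measurements defining $q$;
- an entropy argument showing that a weakly magnetized domain must leak magnetization.

Section II defines the problem, Sec. III develops the method, and Sec. IV states and proves the results. We conclude in Sec. V. The mean-square estimate is proved in the Appendix.

## II. Quantum circuit model and full counting statistics

One time step applies the gate

$$
e^{-i\mathcal J\,\boldsymbol\sigma_l\cdot\boldsymbol\sigma_{l+1}}\propto 1-iu_0P,\qquad u_0=\tan2\mathcal J,
$$

to all odd bonds of a qubit chain and then to all even bonds [14]. Here $P$ is the swap. We assume $\mathcal J\notin\frac\pi4\mathbb Z$, which excludes only the identity and swap circuits.

The magnetization $M=\sum_{l\le0}\sigma^z_l$ is measured projectively at times $0$ and $n$, and $q$ is the difference of the outcomes. It is half the change of the imbalance counted in Ref. [6]. An overline denotes the average over outcomes, and $\langle\cdot\rangle$ is the normalized trace. At infinite temperature,

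$$
\mathcal Z(\lambda,n)=\overline{e^{i\lambda q}}=\langle e^{i\lambda M(n)}e^{-i\lambda M}\rangle,\qquad \Gamma(s,n)=\ln\mathcal Z(-is,n).
$$

The sum defining $M$ can be truncated outside the light cone. We have $|q|\le2n$, and spin-flip symmetry makes the distribution even.

We write $\|X\|_p=\langle|X|^p\rangle^{1/p}$. We use Hölder's inequality, convexity of $X\mapsto\langle e^X\rangle$, and the Golden–Thompson inequality $\langle e^{X+Y}\rangle\le\langle e^Xe^Y\rangle$ for Hermitian $X,Y$ [15]. Combined with the Gibbs variational principle, the last of these gives

$$
\langle\omega'Y\rangle\le\mathcal D(\omega'\|\omega)+\ln\langle\omega e^Y\rangle. \tag{2}
$$

Here $\omega,\omega'$ are positive operators with $\langle\omega\rangle=\langle\omega'\rangle=1$, and $\mathcal D(\omega'\|\omega)=\langle\omega'(\ln\omega'-\ln\omega)\rangle$.

Exponential tails of a Hermitian operator are measured by the norm

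$$
\|X\|_\psi=\inf\{b>0:\langle\cosh(X/b)\rangle\le2\},
$$

which satisfies $\|X\|_p\le Cp\|X\|_\psi$. Positive constants $c,C$ may change from line to line. They depend only on $\mathcal J$ and on the small exponent $\varepsilon$ or $\delta$ in use.

## III. Methodology

### A. Auxiliary lines and height operators

We embed the circuit in a lattice of higher dimension, in the spirit of Baxter's $Z$-invariance [16]. The lattice has finitely many directions $e_\alpha$, each with a real rapidity $z_\alpha$, and we add directions as needed. Every edge carries a qubit, except in one direction $e_*$. Edges in that direction carry a large spin $\boldsymbol\tau$ of size $\rho-\frac12$, where $\rho$ is a positive integer, and have rapidity $z_*=\rho$.

An increasing lattice path carries the tensor product of its edge spaces. Two paths that differ by exchanging consecutive steps $\alpha,\beta$ are identified by the unitary $\check R(z_\alpha-z_\beta)$. This is the operator

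$$
R(y)=\frac{y+i(\frac12+\boldsymbol\sigma\cdot\boldsymbol\tau)}{y+i\rho} \tag{3}
$$

followed by the exchange of the two factors. For two qubits, Eq. (3) is read with $\rho=1$ and becomes $(y+iP)/(y+i)$.

These matrices satisfy $R(y)R(-y)=1$ and the Yang–Baxter equation [17]. The identification of two paths is therefore independent of the order of the exchanges. All increasing paths from $a$ to $b$ then describe one matrix algebra $\mathfrak A[a,b]$, and

$$
\mathfrak A[a,c]=\mathfrak A[a,b]\otimes\mathfrak A[b,c]\qquad(a\le b\le c).
$$

Translations $\theta^a$ act on the union of these algebras as commuting, trace-preserving automorphisms. Let $\mathbb E_b$ be the normalized partial trace over the part of a path after $b$. It is the orthogonal projection onto $\mathfrak A_{\le b}=\bigcup_a\mathfrak A[a,b]$.

We define two operator-valued heights through their increments $\nabla_\alpha\Phi(a)=\Phi(a+e_\alpha)-\Phi(a)$. For the *magnetization height* $H$, the increment is twice the $z$ component of the spin on the edge. This is consistent because $\check R$ conserves magnetization.

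The *scalar height* $K$ encodes a quasilocal charge and its current [18]. In a qubit direction,

$$
\nabla_\alpha K(a)=g(z_\alpha)\,\frac{\boldsymbol\tau(a)\cdot\boldsymbol\sigma_\alpha(a)}{\rho},\qquad g(u)=\frac{\rho^2}{(\rho-u)^2+\rho^2}. \tag{4}
$$

Here $\boldsymbol\tau(a)$ lives on the large-spin edge ending at $a$, and $\boldsymbol\sigma_\alpha(a)$ on the qubit edge starting at $a$.

To check consistency, let $U$ carry the large spin across $\alpha$ and then $\beta$. Equation (3) gives

$$
i\rho\,U^{-1}\partial_{z_*}U=\nabla_\alpha K(a)+\nabla_\beta K(a+e_\alpha)+\text{const}.
$$

By the Yang–Baxter equation, exchanging $\alpha$ and $\beta$ changes $U$ only by identifications independent of $z_*$. The right side is thus symmetric in $\alpha$ and $\beta$.

For the remaining direction we use the $R$-matrix of two large spins [17]. On total spin $S$ it equals $\check R_{**}(y)=\prod_{k=1}^S\frac{k-iy}{k+iy}$. If $U(z_1,z_2)$ carries two large spins across a qubit, then

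$$
\check R_{**}(z_1-z_2)\,U(z_1,z_2)=U(z_2,z_1)\,\check R_{**}(z_1-z_2).
$$

Differentiating in $z_1$ at $z_1=z_2$ shows that $\nabla_*K(a)=i\rho\check R_{**}'(0)$ is consistent with Eq. (4). This increment acts on the two large-spin edges meeting at $a$, and

$$
\|\nabla_*K\|_\infty\le C\rho\ln(2\rho). \tag{5}
$$

From now on $\Phi$ denotes either $H$ or $K$. Each qubit increment has norm at most $2$ and satisfies $\mathbb E_a\nabla_\alpha\Phi(a)=0$. Removing increments one at a time with the Golden–Thompson inequality gives

$$
\langle e^{\nu[\Phi(b)-\Phi(a)]}\rangle\le e^{2\nu^2\ell}\qquad(\nu\in\mathbb R) \tag{6}
$$

whenever $b-a$ consists of at most $\ell$ forward qubit steps.

The physical circuit is the plane spanned by two qubit directions with $z_x=u_0$ and $z_y=0$. The chain is a staircase path in this plane, and one time step moves each of its vertices by $v=e_y-e_x$. Hence, for any $a$,

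$$
\mathcal Z(\lambda,n)=\langle e^{i\lambda H(a+nv)}e^{-i\lambda H(a)}\rangle. \tag{7}
$$

Heights are measured here from any point below all points involved. The choice does not matter.

### B. Filtering the current

A *filter of length at most $\ell$* is a probability distribution $w$ on a box $[0,\beta]$, where $\beta$ consists of at most $\ell$ qubit steps. It acts by $wX=\sum_bw(b)\theta^bX$ on operators and by $w\Phi(a)=\sum_bw(b)\Phi(a+b)$ on heights. Filters commute and contract all our norms. Their lengths add under composition.

By Eq. (6) and convexity, filtering changes a height by order $\sqrt\ell$. Its effect on the current

$$
J=\Phi(e_y)-\Phi(e_x),
$$

which is the change of height in one time step, can be much stronger.

**Proposition 1.** Let $\delta>0$ and $\ell\ge1$. If $\Phi=K$, assume $\ell\le\rho^2$. There is a filter $w$ of length at most $\ell$ with $\|wJ\|_2\le C\ell^{-1+\delta}$.

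A plain spatial average would give only $\ell^{-1/2}$. The improvement, proved in the Appendix, comes from averaging along auxiliary directions with widely separated rapidities.

### C. From mean-square to exponential bounds

**Proposition 2.** Under the same assumptions, there is a filter $w$ of length at most $\ell$ with $\|wJ\|_\psi\le C\ell^{-1+\delta}$.

*Proof.* We alternate two averages. One improves the far tail, and the other improves typical values.

Suppose that $w$ has length at most $\ell\ge2$, is supported in $[0,\beta]$, and satisfies $\|wJ\|_\psi\le b$. Put $\beta'=\beta+e_x+e_y$, and let $w_N$ be uniform on $\{j\beta':0\le j<N\}$.

Set $X_j=\theta^{j\beta'}wJ/b$. Then $\mathbb E_{j\beta'}e^{\pm X_j}$ is a scalar, and so is at most $4$. For $H$, this holds because $X_j\in\mathfrak A[j\beta',(j+1)\beta']$. For $K$, the partial trace leaves an $SU(2)$-invariant operator on one large spin, and Schur's lemma applies.

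The operators $X_0,\dots,X_{j-1}$ lie in $\mathfrak A_{\le j\beta'}$. Repeated use of the Golden–Thompson inequality therefore gives

$$
\langle\cosh(Nw_NwJ/b)\rangle\le4^N.
$$

Now apply the filter $w'$ of Proposition 1, and let $X=w'w_NwJ$. The combined length is at most $2N\ell$. By convexity and commutativity of filters, $X$ obeys both

$$
\langle\cosh(NX/b)\rangle\le4^N\qquad\text{and}\qquad\|X\|_2\le C\ell^{-1+\delta}.
$$

Let $b'=\max(2b/N,\ell^{-1+2\delta})$. By Chebyshev's inequality, the spectral weight of $|X|>b'$ is at most $C\ell^{-2\delta}$. Cauchy–Schwarz and $\cosh^2t\le\cosh2t$ then give

$$
\langle\cosh(X/b')\rangle\le\cosh1+C\ell^{-\delta}2^N.
$$

Fix $N\ge2$ so large that $2/N\le(2N)^{-1+2\delta}$. The right side is at most $2$ once $\ell$ exceeds a constant, and then $\|X\|_\psi\le b'$. Start at that constant with the trivial filter and iterate $\ell\to2N\ell$. This yields the bound $C\ell^{-1+2\delta}$ along a geometric sequence of lengths, and hence for all $\ell$. Since $\delta$ is arbitrary, the proposition follows. ∎

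## IV. Application to magnetization transport in the Heisenberg circuit

**Theorem.** Let $\mathcal J\notin\frac\pi4\mathbb Z$ and $0<\varepsilon<1/3$. There are $c,C>0$ with the following properties.

**(a) Generating function.** Equation (1) holds for all $n\ge1$ and all real $|s|\le1$.

**(b) Moments.** For all integers $n,k\ge1$,

$$
\big(\overline{q^{2k}}\big)^{1/2k}\le Ck\,(n/k)^{1/3+\varepsilon}. \tag{8}
$$

Moreover, $\overline{q^2}\ge c\,n^{2/3-\varepsilon}$ for $n\ge C$.

**(c) Tails.** For $Cn^{1/3}\le x\le cn$,

$$
c\,e^{-Cn(x/n)^{3/2-\varepsilon}}\le\Pr(q\ge x)\le C\,e^{-cn(x/n)^{3/2+\varepsilon}}.
$$

### A. Upper bounds

The two measured observables do not commute, so the moments of $q$ are not those of their difference. We work with their exponentials instead. Put $a_t=e_x+tv$ and

$$
\mathcal V(\zeta)=e^{\zeta H(a_n)}e^{-\zeta H(a_0)}.
$$

Inserting the spectral projections of the two heights gives $\overline{q^{2k}}=\|\mathcal V^{(k)}(0)\|_2^2$.

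For $k>n$, Eq. (8) follows from $|q|\le2n$. Otherwise let $\ell=\lceil(n/k)^{2/3}\rceil$, take $w$ from Proposition 2, and set $\bar H=w_kwH$. The difference $B_t=\bar H(a_t)-H(a_t)$ is supported above $a_t$, so it commutes with $H(a_t)$. Therefore

$$
\mathcal V(\zeta)=e^{-\zeta B_n}\,U_{n-1}\cdots U_0\,e^{\zeta B_0},\qquad U_t=e^{\zeta\bar H(a_{t+1})}e^{-\zeta\bar H(a_t)}. \tag{9}
$$

Equation (6) implies $\|B_t\|_{2k}\le Ck\sqrt\ell$.

All the $U_t$ are translates of $U_0$. For $\alpha=x,y$, let $F_\alpha=wH(e_\alpha)-H(0)$. This operator lies in $\mathfrak A[0,\beta']$ and commutes with the total magnetization of that box. The heights $H(j\beta')$ consequently cancel from $U_0$, leaving a tensor product over boxes:

$$
U_0=\bigotimes_{j=0}^{k-1}\theta^{j\beta'}(1+X),\qquad X=\int_0^{\zeta/k}e^{\xi F_y}\,(wJ)\,e^{-\xi F_x}\,d\xi.
$$

Let $|\zeta|\le\zeta_0=c\,\ell^{-1/2-\delta}$ and $1\le r\le2k$. By Eq. (6), both exponentials in the integrand have bounded $3r$-norm. Proposition 2 and Hölder's inequality give

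$$
\|X\|_r^r\le r!\,(\eta/k)^r,\qquad\eta=C\zeta_0\ell^{-1+\delta}.
$$

We choose the constant in $\zeta_0$ so that $\eta\le\ell^{-3/2}/8$. In particular, $n\eta\le k$.

Expand $\|U_0-1\|_{2k}^{2k}$ and apply Hölder's inequality within each box. No box occurs more than $2k$ times in a term. We can therefore bound the result by replacing the copies of $X$ with independent exponential random variables of mean $\eta/k$. If $\Sigma$ is their sum, then

$$
\|U_0-1\|_{2k}\le\|e^\Sigma-1\|_{2k}\le\|\Sigma\|_{4k}\|e^\Sigma\|_{4k}\le\frac{5\eta}{(1-4\eta)^{1/4}}\le6\eta.
$$

By Cauchy's estimate, the coefficient of $\zeta^m$ in $U_t$ has $2k$-norm at most $6\eta\zeta_0^{-m}$ for $m\ge1$.

Now extract the coefficient of $\zeta^k$ in Eq. (9), using the Hölder exponent $2k/m$ for a factor of order $m$. Its $2$-norm is at most the coefficient of $\zeta^k$ in

$$
e^{Ck\sqrt\ell\,\zeta}\Big(1+\frac{6\eta\zeta}{\zeta_0-\zeta}\Big)^n.
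$$

This series has nonnegative coefficients, and its value at $\zeta_0/2$ is at most $e^{Ck}$. Thus $\|\mathcal V^{(k)}(0)\|_2\le k!\,(C/\zeta_0)^k$, which proves Eq. (8).

Finally, put $\gamma=1/3+\varepsilon$ and $A=n(C|s|)^{1/\gamma}$. Summing the even moments and using $(A/k)^k\le2^{-k}e^{2A}$ gives

$$
\Gamma(s,n)\le\ln\Big[1+\sum_{k\ge1}(A/k)^{2\gamma k}\Big]\le C+Cn|s|^{1/\gamma}. \tag{10}
$$

After renaming $\varepsilon$, this is the upper bound in (a).

### B. Lower bounds

The mean current of the scalar charge depends on the magnetization. This charge therefore accumulates at the edge of a magnetized domain, so the domain cannot be stationary. We quantify this with relative entropy, in the spirit of Yau's method [19].

Fix a small $\delta>0$ and an integer $N\ge1$. Assume that $T=n/N$ exceeds a large constant, and set $\rho=\lceil T^{1/3+6\delta}\rceil\le T$. Take the filter $w$ of Proposition 2 for $\Phi=K$ and $\ell=\rho^2$. With $\mathbf b=\beta'+e_*$, call $[j\mathbf b,(j+1)\mathbf b]$ cell $j$.

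We magnetize cells $-N,\dots,-1$ by choosing the state

$$
\omega\propto\exp\big\{[H(0)-H(-N\mathbf b)]/\rho\big\}.
$$

It is a product over cells. Each cell has one large spin and at most $\rho^2+2$ qubits, so its factor has bounded $2$-norm. Hence $\|\omega\|_2\le C^N$ and $\mathcal D(\omega\|1)\le CN$.

**Entropy and transferred magnetization.** Let $Q_a(t)=H(a+tv)-H(a)$. Equations (2) and (7) and the Golden–Thompson inequality give

$$
|s|\,|\langle\omega Q_a(t)\rangle|\le CN+\Gamma(s,t). \tag{11}
$$

The definition of $\omega$ gives the identity

$$
\mathcal D_t:=\mathcal D(\omega\|\theta^{tv}\omega)=\rho^{-1}\big\langle\omega\,[Q_{-N\mathbf b}(t)-Q_0(t)]\big\rangle. \tag{12}
$$

Using Eqs. (10) and (11) with $\gamma=1/3+\delta$ and $s=T^{-\gamma}$, we find

$$
\mathcal D_t\le CNT^{-5\delta}\qquad(0\le t\le n). \tag{13}
$$

**Small entropy prevents change.** Let $Y=\sum_jY_j$ have at most $2N$ Hermitian terms, where $Y_j$ acts on cells $j,j+1$ and $\|Y_j\|_\psi\le b$. We claim that

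$$
|\langle\omega(\theta^{tv}Y-Y)\rangle|\le Cb\sqrt{N\mathcal D_t}\qquad(0\le t\le n). \tag{14}
$$

By Cauchy–Schwarz on two cells, $\langle\omega e^{|Y_j|/2b}\rangle\le C$. Consequently,

$$
\ln\big\langle\omega\, e^{\nu(Y_j-\langle\omega Y_j\rangle)/b}\big\rangle\le C\nu^2\qquad(|\nu|\le c).
$$

The terms with even $j$ are independent in $\omega$, as are those with odd $j$. Apply Eq. (2) to the translate of each group, with reference state $\theta^{tv}\omega$. This bounds the left side of Eq. (14) by $Cb(\mathcal D_t/\nu+N\nu)$ for $0<\nu\le c$. By Eq. (13), we may take $\nu=\sqrt{\mathcal D_t/N}$, which proves the claim.

**The scalar charge does change.** Put $K_j=wK(j\mathbf b+e_*+e_x)$ and

$$
\Xi=\frac1N\sum_{j=0}^{N-1}(K_j-K_{j-N}).
$$

The one-step change $\theta^vK_j-K_j$ is a translate of $wJ$ supported in cell $j$. Its $\psi$-norm is at most $C\rho^{-2+2\delta}$.

Its mean is known exactly, because the state of a cell is a product along every path through that cell. The mean vanishes for $j\ge0$. For $-N\le j<0$, Eq. (4) gives the value

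$$
p=[g(0)-g(u_0)]\,\frac{m_*}{\rho}\tanh\frac1\rho,
$$

where $m_*\ge c\rho$ is the mean of $\tau^z$ under the weight $e^{2\tau^z/\rho}$. Since $g(u_0)-g(0)=u_0/2\rho+O(\rho^{-2})$ and $u_0\ne0$, we have $|p|\ge c\rho^{-2}$.

Apply Eq. (14) to $Y=\theta^v\Xi-\Xi$. At each time $t<n$, its mean differs from $-p$ by at most

$$
C\rho^{-2+2\delta}\sqrt{\mathcal D_t/N}\le C\rho^{-2}T^{-\delta/2}\le|p|/2.
$$

Summing over $t$ gives

$$
|\langle\omega(\theta^{nv}\Xi-\Xi)\rangle|\ge c\,n\rho^{-2}. \tag{15}
$$

We can also write $\Xi$ as a sum of the differences $K_{j+1}-K_j$ with coefficients in $[0,1]$. Each difference acts on two adjacent cells. By Eqs. (5) and (6), its $\psi$-norm is at most $C\rho\ln\rho$. Applying Eq. (14) to $Y=\Xi$ and comparing with Eq. (15) yields

$$
\mathcal D_n\ge\frac{c\,n^2}{N\rho^6\ln^2\rho}\ge cNT^{-37\delta}.
$$

By Eq. (12), one of the two edges $a$ of the domain satisfies

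$$
|\langle\omega Q_a(n)\rangle|\ge cN\,(n/N)^{1/3-31\delta}. \tag{16}
$$

**Completion of (a) and (b).** Take $N=1$. Since $\|\omega\|_2\le C$ and $\overline{q^2}=\|Q_a(n)\|_2^2$, Cauchy–Schwarz gives the variance bound in (b).

For (a), take $N=\lfloor c_1n|s|^{1/(1/3-31\delta)}\rfloor$ with a small constant $c_1$. If $N\ge1$, then $n/N\ge1/c_1$ is large, and Eqs. (11) and (16) give $\Gamma(s,n)\ge N$. If $N=0$, the same inequality holds because $\Gamma\ge0$. Choosing $\delta$ small proves the lower bound in Eq. (1).

### C. Tails and self-similar scaling

Put $y=x/n$. The upper bound in (c) follows from $\Pr(q\ge x)\le e^{\Gamma(s,n)-sx}$ at $s=c\,y^{1/(2-\varepsilon)}$.

For the lower bound, take $s=C_1y^{1/(2+\varepsilon)}$ with $C_1$ large. In the stated range of $x$, we have $2s\le1$, and $ns^{3+\varepsilon}\ge ny^{3/2}$ is large. Part (a) then gives $\Gamma(s,n)-\ln2\ge sx$. By the Paley–Zygmund inequality,

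$$
\Pr(q\ge x)\ge\tfrac14e^{2\Gamma(s,n)-\Gamma(2s,n)}\ge c\,e^{-Cns^{3-\varepsilon}}.
$$

Renaming $\varepsilon$ completes the proof of the theorem. ∎

The theorem has three consequences for the picture drawn in Ref. [6].

First, a single exponent governs all moments. Part (b), with Jensen's inequality and Hölder interpolation, gives

$$
\overline{|q|^r}=n^{r/3+o(1)}\qquad\text{for every fixed }r>0.
$$

In particular, the cumulants obey $\kappa_2=n^{2/3+o(1)}$ and $|\kappa_r|\le n^{r/3+o(1)}$ at every order.

Second, Ref. [6] interprets the scaling collapse as a breakdown of the large-deviation principle. Part (a) makes this more precise. At any fixed real $0<|s|\le1$, the function $\Gamma(s,n)$ still grows linearly in $n$. However, every limit point of $\Gamma/n$ is even and behaves as $|s|^{3+o(1)}$, so it cannot be analytic at $s=0$.

Third, beyond the scale $n^{1/3+\varepsilon}$ both tails have exponent $3/2$. A Gaussian has exponent $2$. The Tracy–Widom and Baik–Rains laws have exponent $3/2$ on one side and $3$ on the other [20].

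## V. Conclusions

We have determined the exponents of the generating function, the absolute moments and the tails of magnetization transfer in the Heisenberg circuit. The results hold at every nontrivial isotropic gate and at arbitrarily large depth. The upper bounds rest on a filter that makes the current small with exponential tails. The lower bounds rest on a scalar charge whose current distinguishes magnetized from unmagnetized regions.

The arbitrarily small losses in the exponents leave several questions open. We do not prove that $q/n^{1/3}$ converges in law, determine its limiting kurtosis, or show that $\Gamma(s,n)/n$ converges. We also do not treat the anisotropic regimes simulated in Ref. [6]. The proof of Proposition 2 for $H$ uses only commuting translations and the tensor structure of boxes, so it may be useful in those regimes too.

## Appendix

### A. Decorrelation of a test qubit

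Up to a phase, the two-qubit matrix $R(y)$ is $e^{i\varphi P}$ with $\cot\varphi=y$. Conjugation by it acts as

$$
\boldsymbol\sigma\mapsto\cos^2\!\varphi\;\boldsymbol\sigma+\sin^2\!\varphi\;\boldsymbol\sigma'\pm\sin\varphi\cos\varphi\;\boldsymbol\sigma\times\boldsymbol\sigma'. \tag{A1}
$$

**Lemma.** Fix an integer $D\ge1$. Let $z\ge1$ and $\Lambda$ be integers, with $\Lambda$ large, and put $L=\Lambda z^2$. Consider a path consisting, in order, of:

1. a *block* of $L$ qubits with rapidity $z$;
2. a *bundle* of qubits with rapidities $y_k\ge\Lambda^2z$, where $\sum_ky_k^{-4}\le2/(\Lambda L)$;
3. the large spin, with $\rho^2\ge\Lambda L$;
4. a *test qubit* with rapidity $|u|\le z/2$.

Let $O$ be the observable $\boldsymbol\tau\cdot\boldsymbol\sigma/\rho$ of the large spin and the test qubit, taken after the block has been moved to the end of the path. Express $O$ on the original path, trace out the block, and keep the part $O'$ that is traceless on the test qubit. Then

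$$
\|O'\|_2\le C_D\sqrt L\,\Lambda^{-D/2}.
$$

The same bound holds for the test spin $\sigma^z$ when the large spin is omitted.

*Proof.* We conjugate $O$ by the crossings of the block with the test qubit, the large spin and the bundle, in that order. The first step produces long Pauli strings on the block. We show that the other two steps rarely shorten them enough to survive the trace.

A block site is *active* in a Pauli string if the string is nontrivial there. Let $\Pi_S$ project onto strings with active set $S$, and let $\Pi_d=\sum_{|S|=d}\Pi_S$.

We need a counting bound. Suppose a linear map $\mathcal M$ satisfies $\|\Pi_{S'}\mathcal M\Pi_S\|\le A\,t^{|S\triangle S'|}$ for $|S|=d$ and $|S'|=d'$, where $t\sqrt L\le1$. Then

$$
\|\Pi_{d'}\mathcal M\Pi_d\|\le4^{d+d'}A\,(t\sqrt L)^{|d-d'|}. \tag{A2}
$$

Indeed, at fixed $k=|S\cap S'|$, each $S$ has at most $2^dL^{d'-k}$ partners, and each $S'$ has at most $2^{d'}L^{d-k}$. The Schur test and a sum over $k$ give Eq. (A2).

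**Test qubit.** Let $f$ be the part of a conjugated Pauli matrix that is traceless on the test qubit. Each block qubit is initially inactive, so Eq. (A1) gives

$$
\sum_d2^{-d}\|\Pi_df\|_2^2=(\cos^4\!\varphi+\sin^2\!\varphi\cos^2\!\varphi)^L=\cos^{2L}\!\varphi\le e^{-\Lambda/4}.
$$

Hence $\|\Pi_{<2D}f\|_2^2\le4^De^{-\Lambda/4}$. The test qubit is a spectator from now on.

**Large spin.** A spherical tensor $X$ of rank at most $l$ on the large spin obeys $\sum_a\|[\tau^a,X]\|_2^2\le l(l+1)\|X\|_2^2$. By $SU(2)$ covariance, one crossing raises the rank by at most $2$. It preserves the rank if the site is inactive both before and after.

By Eq. (3), the part of a crossing that activates a site has norm at most $(l+1)/\rho$. Taking adjoints, the part that deactivates a site has norm at most $(l+3)/\rho$. The other parts are contractions. The initial rank is $1$, so for $d=2D$ and $d'<D$, Eq. (A2) applies with $t=1/\rho$ and $A=C_D$.

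Split $\Pi_{\ge2D}f$ according to the position of its $2D$-th active site, in the order of the crossings. Apply Eq. (A2) to the crossings up to that site. Later crossings are isometries and do not touch the earlier sites. Summing over the position costs at most a factor $\sqrt L$. The operator $\tilde f$ obtained from $\boldsymbol\tau\cdot\boldsymbol\sigma/\rho$ at this stage therefore satisfies

$$
\|\Pi_{<D}\tilde f\|_2\le C_D\sqrt L\,\Lambda^{-D/2},\qquad\|\tilde f\|_2\le2. \tag{A3}
$$

**Bundle.** Define the weight $W=\sum_d\Lambda^{-\min(d,D)}\Pi_d$, and write $(X,Y)=\langle X^\dagger Y\rangle$. We claim that crossing one new bundle qubit, at angle $\varphi$, multiplies $(X,WX)$ by at most

$$
1+C_D\Lambda L\varphi^4. \tag{A4}
$$

Since $|\varphi|\le2/y_k$, the product of these factors is bounded. The lemma then follows from Eq. (A3) and $\Pi_0\le W$.

To prove the claim, write the crossing as $1\otimes X\mapsto\sum_{\mu=0}^3\sigma^\mu\otimes\mathcal L^\mu X$, with $\sigma^0=1$. For complex $\varphi$ with $L|\varphi|^2\le1$,

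$$
\begin{aligned}
\|\Pi_{S'}\mathcal L^a\Pi_S\|&\le C^{1+|S|+|S'|}\,|\varphi|^{|S\triangle S'|+1}\qquad(a=1,2,3),\\
\|\Pi_{S'}(\mathcal L^0-1)\Pi_S\|&\le C^{1+|S|+|S'|}\,|\varphi|^{|S\triangle S'|+2}.
\end{aligned} \tag{A5}
$$

To see this, multiply the norms site by site. A site outside $S\cup S'$ contributes $1+O(|\varphi|^2)$, a site in $S\cap S'$ contributes $O(1)$, and a site in $S\triangle S'$ contributes $O(|\varphi|)$. By Eq. (A1), the bundle qubit first leaves the identity at a site of $S$, at the cost of one extra power of $\varphi$. A final return to the identity occurs at a site of $S'$ and costs another. If it never leaves, the amplitude is $\cos^{2|S|}\varphi$.

Let $W_0=W-\Lambda^{-D}$, which is supported on $d<D$. The operator

$$
\mathcal B(\varphi)=W^{-1/2}\Big[\sum_\mu\mathcal L^\mu(\bar\varphi)^\dagger\, W_0\,\mathcal L^\mu(\varphi)-W_0\Big]W^{-1/2}
$$

is analytic in $\varphi$. For real $\varphi$ the crossing is an isometry, so $\|\mathcal B\|$ bounds the relative change of $(X,WX)$.

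Take $|\varphi|\le\varphi_0=c_0/\sqrt{\Lambda L}$. By Eqs. (A2) and (A5), the part of $W_0^{1/2}\mathcal L^aW^{-1/2}$ from degree $d$ to degree $d'<D$ has norm at most $\varphi_0C^{1+d+d'}c_0^{|d-d'|}$. This is summable over $d$ for small $c_0$. The same holds for $\mathcal L^0-1$ with an extra factor $\varphi_0$. Hence $\|\mathcal B\|\le C_D\varphi_0^2$ on this disc.

For large $\Lambda$, the actual angles lie in the disc. If $\mathcal B$ vanishes to fourth order at zero, the Schwarz lemma gives $\|\mathcal B\|\le C_D\varphi^4/\varphi_0^2$, which is Eq. (A4).

**Cancellation through third order.** On block site $k$, define $\mathsf D_k^a=\frac i2[\sigma_k^a,\cdot\,]$ and $\mathsf A_k^a=\frac12\{\sigma_k^a,\cdot\,\}$. The generator $G_k=i[P,\cdot\,]$ of the $k$-th crossing acts as

$$
G_k(1\otimes X)=\sigma^a\otimes\mathsf D^a_kX,\qquad G_k(\sigma^a\otimes X)=1\otimes\mathsf D_k^aX+\epsilon^{abc}\sigma^c\otimes\mathsf A_k^bX.
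$$

The $\mathsf D_k^a$ commute with $W_0$. Thus $[W_0,G_k]$ acts entirely within the sector traceless on the bundle qubit, and orders one and two vanish.

Put $\mathsf C_k^b=[W_0,\mathsf A_k^b]$. Up to a common sign, the third-order nested commutators contribute

$$
\epsilon^{abc}\big(\mathsf D_l^c\mathsf C_k^b\mathsf D_m^a+\mathsf D_m^c\mathsf C_k^b\mathsf D_l^a\big),\qquad k\ge l\ge m,
$$

divided by the factorials of the index multiplicities. For distinct indices this vanishes by antisymmetry. For $k=l=m$ it vanishes because $\mathsf A_k$ deactivates an active site.

On one site, $[\mathsf D^a,\mathsf D^b]=-\epsilon^{abc}\mathsf D^c$ and $[\mathsf D^a,\mathsf C^b]=-\epsilon^{abc}\mathsf C^c$. The cases $k>l=m$ and $k=l>m$ therefore give $-2\,\mathsf C_k\cdot\mathsf D_m$ and $+2\,\mathsf C_k\cdot\mathsf D_m$. Both have weight $1/2$, so they cancel. ∎

### B. Construction of the filter

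We now prove Proposition 1. For $\Phi=H$, omit the large spin and the shifts by $e_*$ below.

Fix an integer $m\ge\max(2,2/\delta)$ and put $D=6m(m+1)$. For a large integer $\Lambda$, define

$$
z_i=\Lambda^{mi},\qquad L_i=\Lambda z_i^2,\qquad\ell_i=z_{i+1}^2/\Lambda^2,\qquad\ell=z_{m+1}^2.
$$

Introduce *probe directions* $e_1,\dots,e_m$ with rapidities $z_1,\dots,z_m$. Introduce separate *test directions* $e_u$, one for each rapidity $u$ in the union of the sets

$$
\mathcal N_0=\{0,u_0\},\qquad\mathcal N_i=\{0,z_i,\dots,Dz_i\}\quad(1\le i\le m).
$$

The test directions with rapidities $0$ and $u_0$ are the physical ones.

Let $A_i$ average over $\ell_i$ consecutive translations along $e_i$, and let $A_{>i}=A_{i+1}\cdots A_m$. The filter $w$ is $A_{>0}$ composed with an average over $\ell$ consecutive translations in every test direction. Its length is at most $C\ell$.

The filter $A_{>i}$ is supported in $[0,\beta_i]$, where $\beta_i=\sum_{j>i}\ell_je_j$, and

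$$
\sum_{j>i}\ell_jz_j^{-4}\le\frac{2}{\Lambda^2z_i^2}=\frac2{\Lambda L_i}. \tag{A6}
$$

We split the partly filtered increment into a conditional mean and a remainder:

$$
A_{>i}\nabla_u\Phi(0)=\chi_i(u)+Y_i(u),\qquad\chi_i(u)=\mathbb E_{\beta_i}A_{>i}\nabla_u\Phi(0).
$$

**The remainder is small.** Let $|u|\le z_i/2$. Since $A_i\chi_i\in\mathfrak A_{\le\beta_{i-1}}$, we have $\|Y_{i-1}\|_2\le\|A_iY_i\|_2$.

For $k\ge L_i$, the operator $\theta^{ke_i}Y_i$ is supported above $L_ie_i-e_*$ and is orthogonal to $\mathfrak A_{\le\beta_i+ke_i}$. Its overlap with $Y_i$ is therefore an average of its overlaps with $\nabla_u\Phi(b)$, for $0\le b\le\beta_i$.

For each $b$, use the path from $-e_*$ with successive displacements $L_ie_i$, $b$, $e_*$ and $e_u$. The support property lets us trace out the first segment. The orthogonality lets us discard the part that is trivial on the last edge. By Eq. (A6), the lemma applies and bounds the overlap by $C\sqrt{L_i}\,\Lambda^{-D/2}\le C/\ell$. Hence

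$$
\|Y_{i-1}\|_2^2\le\frac{2L_i}{\ell_i}\|Y_i\|_2^2+\frac C\ell,\qquad\frac{L_i}{\ell_i}=\Lambda^{3-2m}.
$$

Starting from $\|Y_m\|_2\le2$, we obtain

$$
\|Y_i(u)\|_2\le C\Lambda^{3m/2}z_i/z_m\qquad(|u|\le z_{i+1}/2).
$$

The operator $Y_i(u)$ lies in $\mathfrak A_{\le\beta_i+e_u}$ and is orthogonal to $\mathfrak A_{\le\beta_i}$. Its translates along $e_u$ are thus mutually orthogonal, and averaging them gains a factor $\ell^{-1/2}$. Writing $w=w^{(i)}A_{>i}$, we conclude that

$$
\|w\nabla_u\Phi(0)-w^{(i)}\chi_i(u)\|_2\le\frac{C\Lambda^{3m/2}z_i}{z_m\sqrt\ell}\qquad(u\in\mathcal N_{i-1}\cup\mathcal N_i). \tag{A7}
$$

**The conditional mean is analytic.** To compute $\mathbb E_{\beta_i}\nabla_u\Phi(b)$, conjugate the test spin through the qubits between $b$ and $\beta_i$, and then trace out the test qubit. By Eq. (A1), the result is a rational function of $u$ with values in the fixed algebra $\mathfrak A[-e_*,\beta_i]$.

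For a complex rapidity difference $y$, each crossing multiplies the squared norm by at most

$$
\frac{(1+|y|^2)^2}{|1+y^2|^2}=1+\frac{4(\operatorname{Im}y)^2}{|1+y^2|^2}.
$$

By Eq. (A6), the product of these factors is bounded on the disc $|u|\le\Lambda z_i$. The function $g$ is also bounded there. Thus $\chi_i$ is analytic and bounded in $2$-norm on this disc.

On $|u|\le Dz_i$, its Taylor polynomial of degree $D$ has error $O(\Lambda^{-D})$. Lagrange interpolation at the points of $\mathcal N_i$ therefore gives, for $u\in\mathcal N_{i-1}$,

$$
\chi_i(u)-\chi_i(0)=\sum_{k=1}^Dc_k(u)\,[\chi_i(kz_i)-\chi_i(0)]+O(1/\ell). \tag{A8}
$$

The Lagrange polynomials $c_k$ vanish at zero, so $|c_k(u)|\le Cz_{i-1}/z_i$.

**Iteration over scales.** Let $\Delta_i=\max_{u\in\mathcal N_i}\|w[\nabla_u\Phi(0)-\nabla_0\Phi(0)]\|_2$. Equations (A7) and (A8) give

$$
\Delta_{i-1}\le C\frac{z_{i-1}}{z_i}\Delta_i+\frac{C\Lambda^{3m/2}z_i}{z_m\sqrt\ell}.
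$$

Orthogonality along the test directions gives $\Delta_m\le C/\sqrt\ell$. After $m$ steps,

$$
\|wJ\|_2=\Delta_0\le\frac{C\Lambda^{5m/2}}{z_m\sqrt\ell}=\frac{C\Lambda^{7m/2}}\ell\le C\ell^{-1+\delta}.
$$

For a prescribed length, take the largest $\Lambda$ for which this filter fits. Lengths below a constant are covered by the trivial filter. This proves Proposition 1. ∎

## References

[1] M. Ljubotina, M. Žnidarič and T. Prosen, Phys. Rev. Lett. **122**, 210602 (2019).

[2] S. Gopalakrishnan and R. Vasseur, Phys. Rev. Lett. **122**, 127202 (2019).

[3] E. Rosenberg *et al.*, Science **384**, 48 (2024).

[4] Ž. Krajnik, J. Schmidt, E. Ilievski and T. Prosen, Phys. Rev. Lett. **132**, 017101 (2024).

[5] A. Valli *et al.*, Phys. Rev. Lett. **135**, 100401 (2025).

[6] H. K. Yadalam and M. T. Mitchison, *Process-tensor approach to full counting statistics of charge transport in quantum many-body circuits*, arXiv:2603.28894.

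[7] T. Yoshimura, Ž. Krajnik, A. Bastianello and E. Ilievski, arXiv:2602.24242.

[8] T. Ishiyama, T. Kurose, K. Fujimoto and T. Sasamoto, arXiv:2609.37512.

[9] J. Kethepalli, A. Urilyon and J. De Nardis, arXiv:2611.33274.

[10] K. Takasan, *Microscopic proof of spin transport and crossover exponents in the XXZ chain at infinite temperature*, arXiv:2612.51189.

[11] procrastinine, *Superdiffusion with z = 3/2 in rational spin chains*, GitHub manuscript, as cited in Ref. [10].

[12] TheorySwampland, *Spin transport moments and a reversible fluctuation flow in the infinite-temperature XXX chain*, GitHub manuscript, as cited in Ref. [10].

[13] S. Cao, X. Yu and X. Li, Hexagon 2612.10412v1, as cited in Ref. [10].

[14] M. Vanicat, L. Zadnik and T. Prosen, Phys. Rev. Lett. **121**, 030606 (2018).

[15] E. Carlen, *Trace inequalities and quantum entropy: an introductory course*, Contemp. Math. **529**, 73 (2010).

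[16] R. J. Baxter, Phil. Trans. R. Soc. A **289**, 315 (1978).

[17] P. P. Kulish, N. Yu. Reshetikhin and E. K. Sklyanin, Lett. Math. Phys. **5**, 393 (1981); L. D. Faddeev, arXiv:hep-th/9605187.

[18] E. Ilievski, M. Medenjak and T. Prosen, Phys. Rev. Lett. **115**, 120601 (2015); B. Pozsgay, Phys. Rev. Lett. **125**, 070602 (2020). A charge whose rapidity equals its auxiliary spin size also enters the lower bound of Ref. [10].

[19] H.-T. Yau, Lett. Math. Phys. **22**, 63 (1991).

[20] C. A. Tracy and H. Widom, Commun. Math. Phys. **159**, 151 (1994); J. Baik and E. M. Rains, J. Stat. Phys. **100**, 523 (2000).
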